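\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ra}{\mathbb R}
\newcommand{\Za}{\mathbb Z}
\newcommand{\Ca}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Du}{\mathcal D}

\begin{document}

\title{\sc Sharp ill-posedness for nonlinear Schr\"odinger equations on manifolds with generic elliptic trapping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider closed or asymptotically conic manifolds whose metric is generic among those with an elliptic closed geodesic. In dimensions $n=2,3$, and for each algebraic nonlinearity $\pm|u|^\alpha u$ which is at most energy critical, we prove that the exponent $\frac n2-\frac1\alpha$ in the local theory of Burq, G\'erard and Tzvetkov is optimal. Below it, the Schr\"odinger flow is not Lipschitz near zero, and it is not uniformly continuous for a dense set of subcritical exponents. In particular, the three dimensional quintic equation has no Lipschitz small data theory in the energy space, for metrics as close as one wishes to a flat torus or a round sphere, and for some compactly supported perturbations of $\Ra^3$. We first show, in all dimensions, that elliptic trapping generically causes the largest possible loss in Strichartz inequalities. We then show that such a loss always produces long lived nonlinear pulses.
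\end{abstract}

\section{Introduction and main results}

Let $(\M,G)$ be a Riemannian manifold of dimension $n\ge2$ without boundary, either closed or asymptotically conic in the sense of \cite{BM}, and let $P=-\Delta_G$. We are interested in the equation
\begin{equation}
i\partial_tu-Pu=\pm|u|^\alpha u,\qquad \alpha\in\{2,4,6,\dots\}. \tag{NLS}
\end{equation}
On $\Ra^n$, Strichartz inequalities allow one to solve it by iteration in $H^s$ down to the scaling exponent $s_c=\frac n2-\frac2\alpha$. Trapped geodesics may spoil these inequalities. What survives in every geometry is the estimate of Burq, G\'erard and Tzvetkov \cite{BGT}: if $p,q\ge2$ and $\frac2p+\frac nq\le\frac n2$, then
\begin{equation}\label{Str}
\|e^{-itP}u_0\|_{L^p([0,1],L^q)}\le C\|u_0\|_{H^s}
\end{equation}
for $s>\frac n2-\frac nq-\frac1p$. This costs $1/p$ derivatives more than on $\Ra^n$. As shown in \cite{BGT}, it gives local well-posedness of (NLS), with a Lipschitz flow, when
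\[ s>s_*:=\frac n2-\frac1\alpha . \]

The geometries that are well understood all do better. Bouclet and Mizutani \cite{BM}, extending the local in time result of \cite{BGH}, proved global estimates without loss when the trapped set is hyperbolic and filamentary, and deduced a small data theory at the critical regularity for the $L^2$ critical equation. See \cite{HSTZ,Zh} for thicker hyperbolic sets on surfaces. On flat tori, the cubic equation in dimension two is well-posed for $s>0$ \cite{Bo}. On $\mathbb S^2$ the threshold is $1/4$ \cite{BGT1,BGT2}, whereas $s_*=1/2$. The quintic equation has a Lipschitz small data theory in $H^1$ on $\mathbb T^3$ \cite{HTT} and on three dimensional Zoll manifolds \cite{He}, whereas $s_*=5/4$. As for (\ref{Str}), it is sharp on spheres at the endpoint $p=2$, but better estimates hold there for other exponents \cite{BGT,HS}.

One is thus led to ask whether $s_*$ reflects the equation or only the method. The corresponding linear question is raised for instance in \cite{BSS,BGH}. The usual counterexamples are built on one eigenfunction or quasimode. Near an elliptic geodesic of a surface they give instability below $H^{1/4}$ \cite{Th}. An obstruction below $H^{1/2}$ on a torus of revolution, also based on one eigenfunction, is stated in the survey \cite{Wa}; we make no use of it.

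There are two obstacles to reaching $s_*$. The first is linear. By Sogge's bounds, one eigenfunction on a surface loses at most $1/8$ derivative in $L^4$, not $1/4$. To saturate (\ref{Str}) at frequency $\lambda$, a wave must refocus about $\lambda$ times in unit time. Even a periodic geodesic flow does not achieve this, because the eigenvalues then depend quadratically on an integer. The second obstacle is nonlinear. Saturation up to $\lambda^\epsilon$ shows that a Picard iterate is unbounded, but says little about solutions. To see an instability one has to follow them well beyond the nonlinear time, and the stability constant provided by (\ref{Str}) is then $\exp(\lambda^\epsilon)$.

We overcome both obstacles, and find that the worst behaviour is typical as soon as there is stable trapping.

\begin{defi}
A closed geodesic is {\bf elliptic} if the eigenvalues of its linearized Poincar\'e map are simple and of modulus one.

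The equation {\rm(NLS)} is {\bf uniformly stable} in $H^s$ if there are $\varepsilon,T>0$ and a modulus of continuity $\varpi$ such that
\[ \|u(t)-v(t)\|_{H^s}\le\varpi\big(\|u(0)-v(0)\|_{H^s}\big) \]
for all $t\le T$ and all solutions $u,v\in C([0,t],H^\infty)$ whose data have $H^s$ norm at most $\varepsilon$. It is {\bf Lipschitz stable} if $\varpi$ can be taken linear.
\end{defi}

Fix a nonempty open set $\mathcal O\Subset\M$, for instance $\mathcal O=\M$ in the closed case. Among the metrics that agree with a given one outside $\mathcal O$, with the $C^\infty$ topology, let $\mathscr E$ be the set of those having an elliptic closed geodesic in $\mathcal O$. It is open, hence a Baire space.

\begin{theo}[Generic ill-posedness]\label{thA}
Let $n=2$ and $\alpha\ge2$ be even, or $n=3$ and $\alpha\in\{2,4\}$. For $G$ in a residual subset of $\mathscr E$, and for both signs in {\rm(NLS)}:
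\begin{enumerate}
\item {\rm(NLS)} is not Lipschitz stable in $H^s$ for any $0\le s<s_*$;
\item {\rm(NLS)} is not uniformly stable in $H^s$ for any $s$ in a dense $G_\delta$ subset of $(s_c,s_*)$.
\end{enumerate}
\end{theo}

The closure of $\mathscr E$ contains the round spheres and the flat tori: multiply the metric by $\exp(-\sum\epsilon_iy_i^2)$ near a closed geodesic, with $y$ the normal coordinates and $\epsilon_i>0$ small and distinct. Transplanting a neighborhood of a great circle shows that $\mathscr E$ is never empty. So the theorem applies on every closed surface or three-manifold, and to compactly supported perturbations of $\Ra^2$ and $\Ra^3$.

For the quintic equation in dimension three, the first item includes the energy space and the second one gives exponents above it. We do not prove the second item for every $s$; in particular, in $H^1$ we only obtain the failure of Lipschitz dependence.

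Theorem \ref{thA} is the conjunction of the next two results.

\begin{theo}[Generic maximal loss]\label{thB}
Let $n\ge2$. For $G$ in a residual subset of $\mathscr E$, the estimate {\rm(\ref{Str})} fails for all $p,q\in[2,\infty]$ and all $0\le s<\frac n2-\frac nq-\frac1p$.
\end{theo}

\noindent{\it Proof.} Paragraph \ref{pfB}.

\begin{theo}[From maximal loss to instability]\label{thC}
Let $n,\alpha$ be as in Theorem \ref{thA}. Let $G$ be any metric for which {\rm(\ref{Str})}, with $p=q=\alpha+2$, fails for all $0\le s<\frac n2-\frac{n+1}{\alpha+2}$. Then both conclusions of Theorem \ref{thA} hold.
\end{theo}

\noindent{\it Proof.} Paragraph \ref{pfC}.

\medskip

The paper is organized as follows. Section \ref{secN} collects notation and two known facts. In Section \ref{secF} we create closed geodesics whose Poincar\'e map is tangent to the identity to high order. This combines the perturbation method of Klingenberg and Takens \cite{KT} with an idea used by Gelfreich and Turaev \cite{GT} for area preserving maps. In Section \ref{secM} we design a transversal Hamiltonian with many hyperbolic points, of the type studied in \cite{CP}. Interference between its separatrices cancels the quadratic growth of the eigenvalues, much as dispersion is compensated in a mode-locked laser. Theorem \ref{thB} follows in Section \ref{secS}. Section \ref{secNL}, which is independent of Sections \ref{secF} to \ref{secS}, proves Theorem \ref{thC}. There we turn near maximizers of a Strichartz norm into pulses, in the spirit of dispersion managed solitons \cite{ZGJT}. We control them by a Cauchy--Kovalevskaya argument of Ovsyannikov type, carried out in the time variable.

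\section{Notation}\label{secN}

We write $\|\cdot\|$ for $L^2$ norms and set $d=n-1$. We denote by $a^w$ the semiclassical Weyl quantization and by $\hat\psi$ the unitary semiclassical Fourier transform \cite{Zw}.

\medskip\noindent{\bf Universal estimates.} The manifold has bounded geometry, so Sobolev and Moser inequalities hold. So does the frequency localized estimate of \cite{BGT} (see also \cite{HSTZ} for the noncompact case). With Sobolev embeddings, it gives the following. If $f$ has spectral support in $\{P\le\mu^2\}$, $\mu\ge1$, and $p,q$ are as in (\ref{Str}), then for every interval $I$ and $\epsilon>0$,
\begin{equation}\label{BGT}
\|e^{-itP}f\|_{L^p(I,L^q)}\le C_\epsilon\,\mu^{\frac n2-\frac nq-\frac2p+\epsilon}(1+\mu|I|)^{1/p}\|f\|.
\end{equation}

\medskip\noindent{\bf Propagators.} Let $\Lambda(z,\cdot)$ be a smooth family of real symbols on $T^*\Ra^d$, constant outside a compact set. Let $\mathcal U$ be the propagator of $hD_z\psi=\Lambda^w\psi$ over a fixed interval, possibly followed by an orthogonal change of variables. Assume that the associated canonical map is $C^1$ close to the identity near $0$. Then, microlocally near $0$,
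\begin{equation}\label{FIO}
\mathcal U\psi(y)=\frac{e^{-2\pi i\mathfrak m}}{(2\pi h)^{d/2}}\int e^{i\Sigma(y,\eta)/h}\Big(|\det\partial_y\partial_\eta\Sigma|^{1/2}+h\,a(y,\eta;h)\Big)\hat\psi(\eta)\,d\eta .
\end{equation}
Here $\Sigma$ is the generating function given by the classical action and $a$ is a bounded symbol. The Maslov factor $e^{-2\pi i\mathfrak m}$, $\mathfrak m\in\Ra$, is independent of $h$ and constant under small deformations. This is the usual WKB formula \cite{MF}, and it is uniform in parameters.

\section{Flat closed geodesics}\label{secF}

Let $\gamma\subset\mathcal O$ be a prime closed geodesic. It has finitely many self-intersections, and we call its other points simple. We use Fermi coordinates $(z,y)\in\Ra\times\Ra^d$ with dual variables $(\zeta,\eta)$, and write $x=(y,\eta)$.

For small $\phi\in C_0^\infty(\mathcal O)$, the unit covectors of $e^{2\phi}G$ near $dz$ are given by an equation $\zeta=\Lambda_\phi(z,x)$. The geodesics, parametrized by $z$, are the trajectories of the Hamiltonian $-\Lambda_\phi$. One turn, followed by the holonomy of the normal bundle, defines the Poincar\'e map $F_\phi$. We set $F=F_0$. The map $F^{-1}F_\phi$ has a generating function $y\cdot\eta+\Sigma_\phi$, normalized by the difference of the actions. The first variation of length gives
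\begin{equation}\label{var}
\Sigma_\phi=\mathcal I\phi+O(\phi^2),
\end{equation}
where $\mathcal I\phi(x)$ is the integral of $\phi$ along one turn of the $G$-geodesic issued from $x$.

Let $Y_x$ be the normal Jacobi field with data $x$ at $z=0$. For $e\in\Ra^d$, let $\ell_{z,e}(x)=Y_x(z)\cdot e$.

\begin{defi}
An arc of $\gamma$ is {\bf $K$-flexible} if the powers $\ell_{z,e}^K$, with $z$ in the arc and $e\in\Ra^d$, span the homogeneous polynomials of degree $K$ in $x$. The geodesic $\gamma$ is {\bf $K$-flat} if $F(x)=x+O(|x|^K)$.
\end{defi}

Flexibility is an open condition which only involves the Jacobi equation along the arc. By differentiation, it passes from $K$ to all lower degrees. The purpose of this section is to prove the following.

\begin{prop}\label{flat}
For each $K$, the metrics having a $K$-flat and $K$-flexible prime closed geodesic in $\mathcal O$ are dense in $\mathscr E$.
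\end{prop}

\begin{lemm}\label{jets}
\begin{enumerate}
\item Any arc can be made $K$-flexible for all $K$ by an arbitrarily small $\phi$, supported near the arc and vanishing to second order on $\gamma$.
\item If an arc is $K$-flexible, there is a finite dimensional space of functions $\phi$ on which the $K$-jet of $\Sigma_\phi$ at $x$ is a local diffeomorphism onto the polynomials of degree $\le K$, uniformly for $x$ near $0$. These $\phi$ are supported near finitely many simple points of the arc, which can be taken outside any finite set. Jets at $0$ vanishing to second order are obtained with $\phi$ vanishing to second order on $\gamma$.
\item If moreover $2\le N<K$, any $K$-jet at $0$ which is $O(|x|^{N+1})$ is that of $\Sigma_\phi$ for some $\phi=O(|y|^{N+1})$ with arbitrarily small $C^N$ norm.
\end{enumerate}
\end{lemm}

\begin{proof}
1. Up to sign, $\ell_{z,e}$ is the symplectic product with the Jacobi field $Y$ such that $Y(z)=0$, $Y'(z)=e$. Take $\phi=\frac12\mathsf a(z')y\cdot y$ near $\gamma$, with the symmetric matrix $\mathsf a$ supported in a short simple interval before $z$. This adds a force $\mathsf aY$ to the Jacobi equation, which is arbitrary where $Y\ne0$. Hence $\ell_{z,e}$ can be moved in an open set without changing the forms at earlier times. The $K$-th powers of an open set of linear forms span, so finitely many such steps give $K$-flexibility. Baire's theorem gives all $K$ at once.

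2. If $\phi=\chi(z)(y\cdot e)^j$ near $\gamma$, then $\mathcal I\phi=\int\chi\,\ell_{z,e}^j\,dz+O(|x|^{j+1})$. These functions realize all $K$-jets, in a triangular way. We conclude by (\ref{var}) and the inverse function theorem.

3. For a linear combination of such $\phi$ with a given $j\ge3$, one has $\Sigma_\phi=\mathcal I\phi+O(|x|^{j+1})$ whatever its size. Cutting it off at $|y|\sim\rho$ keeps the jets and makes its $C^N$ norm $O(\rho^{j-N})$. Apply this successively for $j=N+1,\dots,K$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{flat}.} Fix $N\ge4$. We make finitely many perturbations, each arbitrarily small in $C^N$. Let $K'=K+N+2$.

\smallskip\noindent{\it Step 1: a resonant normal form.} Let $\gamma$ be elliptic and prime. Make two disjoint arcs flexible to all orders. Using the first one, arrange three things: $R=dF(0)$ has finite order $q$; it has no resonance of order $\le N$; and the Birkhoff polynomial $B(I)=O(|I|^2)$ has invertible Hessian at $0$. Here $(I,\varphi)$ are the action-angle variables of Birkhoff coordinates, in which
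\[ F=R\circ\exp H_B+O(|x|^N). \]

Choose $D_1$ such that the real polynomials of degree $\le D_1$ in $x$, built from the $q$-th powers of the complex coordinates and their conjugates, realize every $K'$-jet at $\varphi=0$ on the torus $I=(1,\dots,1)$. These polynomials are $R$-invariant. Let $k=D_1+3$ and $K''=3k+1$. By the third item of Lemma \ref{jets}, on the second arc, we may improve the remainder above to $O(|x|^{K''})$.

\smallskip\noindent{\it Step 2: a periodic point without twist.} Let $W$ be one of these polynomials, $\rho>0$ be small and $I^0=\rho^2(1,\dots,1)$. Set
\[ \mathsf h=B(I)-\nabla B(I^0)\cdot I+\rho^{2k}W(x/\rho). \]
It tends to $B$ as $\rho\to0$. The second item of Lemma \ref{jets} provides $\phi\to0$, smooth in $W$, with $F_\phi=R\circ\exp H_{\mathsf h}+O(|x|^{K''})$. Write $I=I^0+\rho^kJ$. In the variables $(\varphi,J)$ we get
\[ F_\phi^q={\rm id}+q\rho^k\big(H_{\mathsf k}+o(1)\big),\qquad \mathsf k=\tfrac12B''(0)J\cdot J+W(\varphi), \]
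with all derivatives in $\varphi$, $J$ and $W$.

After a linear symplectic change of $(\varphi,J)$ near $0$, the first term of $\mathsf k$ is $\frac12\sum\epsilon_iJ_i^2$ with $\epsilon_i=\pm1$. Let the $K'$-jet of $W$ be
\[ \tfrac12\sum\epsilon_i\omega_i^2\varphi_i^2+\sum_{2\le|a|\le K'/2}c_a\varphi^{2a}, \]
with $\omega$ in an open set free of resonances of order $\le K'$. The Birkhoff coefficient of $\mathsf k$ of multi-index $a$ is a nonzero multiple of $c_a$, plus a function of $\omega$ and of the $c_{a'}$ with $|a'|<|a|$. So the map from $(\omega,c)$ to the frequencies and Birkhoff coefficients is a local diffeomorphism, and its range contains a point where all these coefficients vanish.

For small $\rho$, the map $F_\phi^q$ has a fixed point near $0$. Its jet there is that of the flow at time $q\rho^k$ of a polynomial, which converges to the jet of $\mathsf k$ in a $C^1$ way with respect to $(\omega,c)$. We can therefore choose $(\omega,c)$ so that its Birkhoff coefficients vanish and its rotation angles lie in $2\pi\mathbb Q$. This gives a prime closed geodesic $\gamma_1$, which is $K$-flexible since it follows the second arc closely. Its Poincar\'e map $F_1$ satisfies
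\[ F_1^{q_1}(x)=x+O(|x|^{K'}), \]
where $q_1$ is the order of $R_1=dF_1(0)$.

\smallskip\noindent{\it Step 3: a flat orbit.} Choose $x_1$ whose $q_1$ images under the powers of $R_1$ are distinct. For a new small $\rho$, follow the geodesic issued from $\rho x_1$ during $q_1$ turns. Distinct Jacobi fields agree only at isolated times. Away from those times, the first strand is at distance $\ge c\rho$ from the others in $\M$.

The derivatives of order $<K$ of $F_1^{q_1}-{\rm id}$ at $\rho x_1$ are $O(\rho^{N+3})$. By the second item of Lemma \ref{jets}, they are cancelled by some $\phi=O(\rho^{N+3})$, supported away from those times, if $\phi$ acts during the first turn only. To achieve this, multiply $\phi$ by a cutoff to the $c\rho/2$-neighborhood of the first strand. The result is $O(\rho^3)$ in $C^N$. The geodesic is now closed, prime and $K$-flat, and its first strand is $K$-flexible. \qed

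\section{A one dimensional model}\label{secM}

The next proposition provides the transversal Hamiltonian and a large set of frequencies $\tau$ whose squares lie in one arithmetic progression.

\begin{prop}\label{model}
For each integer $m\ge1$ there is $D\ge4$ with the following property. Fix $\mathfrak m\in\Ra$. For a large integer $b$, set
\[ \lambda=b^{m+3},\qquad\delta=b^{-1/(D+1)}. \]
There are a real polynomial $H(x,\xi)$ of degree $\le D$, with coefficients bounded in $b$, and at least $b^{m-1}$ distinct numbers $\tau=\lambda(1+o(1))$ whose squares are congruent modulo $b^m$, such that the following holds. For each $\tau$, with $\hbar=1/(\tau\delta^2)$, there are $\mu\in\Ra$ and $\Psi\in C_0^\infty(-2,2)$ satisfying
\begin{gather}
\delta^{D-1}\mu\equiv2\pi(\tau-\mathfrak m)\pmod{2\pi},\label{m1}\\
\|(H^w(x,\hbar D_x)-\hbar\mu)\Psi\|\le C\hbar^2\log\lambda,\qquad\|(\hbar D_x)^j\Psi\|\le C_j\log\lambda\quad(j\ge0),\label{m2}\\
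\Big|\int\Psi g_b\,dx\Big|\ge c\,\hbar^{\frac1{2m+1}}\quad\mbox{for large }b,\mbox{ whenever }g_b\to1\mbox{ in }C^\infty.\label{m3}
\end{gather}
\end{prop}

\subsection{The quantization condition}

Let $p$ be a real polynomial of degree $J-1$ with simple zeros $x_1<\dots<x_{J-1}$ in $(-1,1)$, close to a fixed such polynomial $p^0$. Set $x_0=-1$, $x_J=1$ and
\[ V=(1-x^2)p^2,\qquad A_j=\int_{x_{j-1}}^{x_j}\sqrt V\,dx\quad(1\le j\le J). \]
The map $p\mapsto(A_j)$ is a local diffeomorphism. Indeed, an element of the kernel of its differential changes sign in each of the $J$ intervals or vanishes identically.

\begin{lemm}\label{WKB}
There are smooth real functions $a_j,\beta_j,\beta_j'$ of $p$, and a universal smooth family $\mathsf T(a)$ of $\Ra$-linear maps of $\Ca$ of determinant one, with $\mathsf T(0)$ not a rotation, such that the following holds. Set
\begin{gather*}
\Phi_j=A_j/\hbar+\mu(\beta_j\log\hbar+\beta_j'),\\
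\mathcal F={\rm Im}\Big(e^{i(\Phi_J-\pi/4)}\,\mathsf T(a_{J-1}\mu)\,e^{i\Phi_{J-1}}\cdots e^{i\Phi_2}\,\mathsf T(a_1\mu)\,e^{i(\Phi_1-\pi/4)}\Big).
\end{gather*}
If $|\mu|\le1$ and $\mathcal F=O(\hbar)$, there is $\Psi_0\in C_0^\infty(-2,2)$ with
\[ \|(\hbar^2D_x^2-V-\hbar\mu)\Psi_0\|\le C\hbar^2|\log\hbar|,\qquad\|(\hbar D_x)^j\Psi_0\|\le C_j|\log\hbar|. \]
Locally uniformly in $(x_0,x_1)$, it satisfies
\begin{equation}\label{cos}
\Psi_0=V^{-1/4}\cos\Big(\int_{-1}^x\Big(\frac{\sqrt V}\hbar+\frac\mu{2\sqrt V}\Big)-\frac\pi4\Big)+O(\hbar).
\end{equation}
\end{lemm}

\begin{proof}
We use comparison equations \cite{Ol}. If $\hbar^2Z''+Q(s)Z=0$ and $s=s(x)$ is increasing, then $\Psi_0=(s')^{-1/2}Z(s)$ satisfies $\hbar^2\Psi_0''+s'^2Q(s)\Psi_0=O(\hbar^2)\Psi_0$. So we look for $s=s_0+\hbar\mu s_1$ with
\[ s'^2Q(s)=V+\hbar\mu+O(\hbar^2). \]

Near $[x_0,x_1)$, take $Q=s$ and define $s_0,s_1$ by
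\[ \tfrac23s_0^{3/2}=\int_{-1}^x\sqrt V,\qquad s_0^{1/2}s_1=\int_{-1}^x\frac1{2\sqrt V}. \]
Both are analytic across $-1$. The choice $Z=\sqrt\pi\,\hbar^{-1/6}{\rm Ai}(-\hbar^{-2/3}s)$ gives (\ref{cos}) and is exponentially small to the left of $-1$. The point $x_J$ is treated symmetrically.

On $(x_{j-1},x_{j+1})$, $1\le j<J$, take $Q=s^2+2\hbar a_j\mu$. The equations are
\[ |s_0|s_0'=\sqrt V,\qquad s_0(x_j)=0,\qquad 2s_0s_0'(s_0s_1)'=1-2a_js_0'^2 . \]
They have smooth solutions if $a_j=1/(2s_0'(x_j)^2)$. Then $Z=\hbar^{-1/4}Y(\hbar^{-1/2}s)$, where $Y''+(t^2+2a)Y=0$ and $a=a_j\mu$. Real solutions of this equation satisfy
\[ Y(t)=|t|^{-1/2}\Big({\rm Re}\big(c_\pm e^{\pm i(t^2/2+a\log|t|)}\big)+O(t^{-2})\Big),\qquad t\to\pm\infty, \]
and this expansion can be differentiated. Define $\mathsf T(a)$ by $c_+=\mathsf T(a)c_-$. It is smooth in $a$, and has determinant one because Wronskians are constant. For $a=0$, the even and odd solutions are $\sqrt t\,J_{\mp1/4}(t^2/2)$ on $t>0$. Thus $\mathsf T(0)$ maps $e^{i\pi/8}$ to $e^{-i\pi/8}$ and $-e^{3i\pi/8}$ to $e^{-3i\pi/8}$, so it is not a rotation.

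Inside $(x_{j-1},x_j)$, the two local solutions have the form $V^{-1/4}{\rm Re}(ce^{i\varphi})+O(\hbar)$ with $\varphi'=\sqrt V/\hbar+\mu/(2\sqrt V)$. Their phases $\varphi$ differ by a constant of the form $\Phi_j$. We match the coefficients $c$ from left to right. The last matching holds up to $O(\hbar)$ when $\mathcal F=O(\hbar)$. The pieces then agree up to $O(\hbar)$ on the overlaps, together with their $\hbar D_x$ derivatives, so gluing them by a partition of unity costs $O(\hbar^2)$. The logarithms come from the bound $|Z|\le C(|s|+\hbar^{1/2})^{-1/2}$.
\end{proof}

Let $\mathcal F_0(\Phi_1,\dots,\Phi_J)$ be the function $\mathcal F$ with each $\mathsf T(a_j\mu)$ replaced by $\mathsf T=\mathsf T(0)$.

\begin{lemm}\label{design}
Given $m$ and $N$, there are $J$, vectors $\ell_j\in\Za^m$ and $\omega^0\in\Ra^J$ such that
\[ \mathcal F_\infty(\theta,\omega)=\mathcal F_0\big((2\pi\ell_j\cdot\theta+\omega_j)_j\big),\qquad\theta\in\Ra^m, \]
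vanishes identically for $\omega=\omega^0$, and such that its $N$-jet at $\theta=0$, as a function of $\omega$, is a submersion at $\omega^0$.
\end{lemm}

\begin{proof}
If $\mathsf S$ is diagonal with determinant one, then $\mathsf Se^{i\pi/2}\mathsf S=e^{i\pi/2}$. By the singular value decomposition, there is thus $\omega_*$ such that $\mathsf Te^{i\omega_*}\mathsf T$ is a rotation.

List the elements $(L_k,\varphi_k)$, $1\le k\le J'$, of $\{0,\dots,N\}^m\times\{0,\pi/4\}$, and let $J=2J'+1$. For even $j$ take $\ell_j=0$ and $\omega_j^0=\omega_*$, so that the maps $\mathsf T$ pair up into rotations. Choose $\ell_j$ and $\omega_j^0$ for odd $j$ so that the $k$-th pair acts on the vector $e^{i(2\pi L_k\cdot\theta+\varphi_k)}$, and so that the final vector is $1$. Then $\mathcal F_\infty(\cdot,\omega^0)=0$.

Let $c_j$ be the vector obtained just after multiplying by $e^{i\Phi_j}$. All later maps preserve area and send $c_j$ to $1$. Hence, at $\omega^0$,
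\[ \partial_{\omega_j}\mathcal F_\infty=\det(c_j,ic_j)=|c_j|^2 . \]
This equals $1$ for odd $j$. For $j=2k$ it equals $C_0+C_1\cos(4\pi L_k\cdot\theta+2\varphi_k+C_2)$, where $C_1\ne0$ because $\mathsf T$ is not a rotation. The complex span of these functions contains all polynomials of degree $\le N$ in the variables $e^{4\pi i\theta_l}-1$, hence all $N$-jets.
\end{proof}

\subsection{Proof of Proposition \ref{model}}

Apply Lemma \ref{design} with $N=m(m+3)$, and fix $p^0$ of degree $J-1$, with actions $A_j^0$. Let $D=\max(2J,4m)$.

\smallskip\noindent{\it The frequencies.} For $\theta\in[0,1]^m$, define
\[ k=\lambda+\sum_{l=1}^m\theta_lb^{l+1},\qquad
\tau^2=(k+\mathfrak m)^2-2\mathfrak m(k-\lambda)-\sum_{l+l'<m}\theta_l\theta_{l'}b^{l+l'+2},\qquad \tau>0, \]
and set $\hbar=1/(\tau\delta^2)$, $\mu=2\pi\delta^{1-D}(\tau-k-\mathfrak m)$. The terms subtracted from $(k+\mathfrak m)^2$ are $O(b^{m+1})$. So $\tau-k-\mathfrak m=O(b^{-2})$ and $\mu=O(b^{-1})$, with all derivatives in $\theta$.

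Call $\theta$ admissible if each $b\theta_l$ is an integer in $[0,b^{1-1/m}]$. These integers are then digits of $k$ in base $b$. There are at least $b^{m-1}$ admissible points, and they give distinct $\tau$. For each of them (\ref{m1}) holds. Expanding the square, we also find $\tau^2\in(\lambda+\mathfrak m)^2+b^m\Za$.

\smallskip\noindent{\it The potential.} Since $b\delta^2\to\infty$, we can pick integers $n_j$ with $2\pi n_j/(b\delta^2)\to A_j^0$. For $\omega$ near $\omega^0$, let $p$ be the polynomial near $p^0$ with actions given by
\[ \delta^2A_j=\frac{2\pi n_j}b+2\pi\sum_{l=1}^m\ell_{j,l}\,b^{-l-1}+\frac{\omega_j}\lambda . \]
For admissible $\theta$, the phase $\Phi_j$ is congruent modulo $2\pi$ to
\[ 2\pi\sum_{l'\le l}\ell_{j,l}\,\theta_{l'}b^{l'-l}+\omega_j\frac k\lambda+(\tau-k)\delta^2A_j+\mu(\beta_j\log\hbar+\beta_j'). \]
This expression makes sense for all $(\theta,\omega)$ and converges to $2\pi\ell_j\cdot\theta+\omega_j$ in $C^\infty$. So at admissible points $\mathcal F$ agrees with a function $\mathcal F_b(\theta,\omega)$, and $\mathcal F_b\to\mathcal F_\infty$ in $C^\infty$.

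By the submersion property, there is $\omega^b\to\omega^0$ for which the $N$-jet of $\mathcal F_b(\cdot,\omega^b)$ at $0$ vanishes. We fix the corresponding $p$. For every admissible $\theta$ we then have
\[ |\mathcal F|\le Cb^{-N/m}=C/\lambda\le C\hbar, \]
and Lemma \ref{WKB} provides $\Psi_0$.

\smallskip\noindent{\it The focus.} Fix $x_*\in(x_0,x_1)$. Let $\Xi'$ be the Taylor polynomial of $\sqrt V$ at $x_*$ of degree $2m-1$, plus $C(x-x_*)^{2m}$, and let $\Xi$ be its primitive vanishing at $0$. For $C$ large,
\[ \Xi'-\sqrt{\max(V,0)}\ge(x-x_*)^{2m}\quad\mbox{on }[-2,2]. \]
Set $H=(\xi+\Xi')^2-V$ and $\Psi=e^{-i\Xi/\hbar}\Psi_0$. Then (\ref{m2}) holds.

To prove (\ref{m3}), split $g_b$ by a cutoff near $x_*$. Away from $x_*$ we have $H(x,0)>0$. A smooth $g$ supported there equals $(H^w-\hbar\mu)(g/H(\cdot,0))+O(\hbar)$, so it contributes $O(\hbar\log\lambda)$. Near $x_*$ we insert (\ref{cos}). One exponential is nonstationary. The other has a single critical point $x_*$, where the derivative of its phase vanishes to order exactly $2m$. Since $\int_\Ra e^{it^{2m+1}}dt\ne0$, its contribution has modulus comparable to $\hbar^{1/(2m+1)}$. \qed

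\section{Strichartz estimates}\label{secS}

\subsection{Quasimodes}

We now realize $H$ as the generator of a Poincar\'e map, and quantize by means of the monodromy operator (compare \cite{SZ}).

\begin{prop}\label{quasi}
For each $m$ there is $K$ such that the following holds. Let $G$ have a $K$-flat and $K$-flexible prime closed geodesic $\gamma\subset\mathcal O$ of length $2\pi$, and let $o$ be a simple point of $\gamma$. Then there are metrics $G_b=e^{2\phi_b}G\to G$, with $\phi_b\in C_0^\infty(\mathcal O)$, and for each $\tau$ of Proposition \ref{model} a function $u_\tau\in C_0^\infty(\M)$, such that, with $P=-\Delta_{G_b}$,
\[ \|u_\tau\|+\|(1+\lambda^{-2}P)^n(P-\tau^2)u_\tau\|\le C\log\lambda,\qquad|u_\tau(o)|\ge\lambda^{\frac{n-1}2-\frac nm}. \]
\end{prop}

\begin{proof}
Put $o$ at $z=0$ and let $h=1/\tau$. With $\chi_0$ a fixed cutoff equal to $1$ near $0$, set
\[ H_\delta(y,\eta)=\delta^{D+1}H(\eta_1/\delta,-y_1/\delta)\,\chi_0(y,\eta). \]
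This symbol is $O(\delta)$ in $C^\infty$ and does not depend on $\tau$. The operator $e^{-iH_\delta^w/h}$ has the form (\ref{FIO}), with Maslov factor $1$ and a phase $\Sigma^\delta=y\cdot\eta+O(\delta)$.

Extend $\Lambda_\phi$ by $1$ outside a neighborhood of $x=0$, using a radial cutoff. Let $\mathcal U_\phi$ be the propagator of $hD_z\psi=\Lambda_\phi^w\psi$ over one turn, followed by the holonomy. It has the form (\ref{FIO}), with a constant $\mathfrak m$ which is the one we use in Proposition \ref{model}. By flatness, its phase is $2\pi+y\cdot\eta+O(|x|^{K+1})$ for $\phi=0$, and the first variation of this phase has the same $K$-jet as $\mathcal I\phi$, up to a triangular isomorphism. By flexibility, there is thus $\phi=\phi_b=O(\delta)$, in a fixed finite dimensional space, for which the phase is $2\pi+\Sigma^\delta+O(|x|^{K+1})$.

Define $\psi$ by
\[ \hat\psi(\eta)=\delta^{-d/2}\Psi(\eta_1/\delta)\chi_1(\eta'/\delta),\qquad\eta'=(\eta_2,\dots,\eta_d), \]
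where $\chi_1\in C_0^\infty$ has integral one (it is omitted if $d=1$). Note that $\delta$ is comparable to a positive power of $h$ depending only on $m$. By (\ref{m2}), $\psi$ is $O(h^\infty)$ for $|y|\ge\delta^{1/2}$. Integrations by parts in (\ref{FIO}) show that its images under both operators are $O(h^\infty)$ for $|y|\ge C\delta^{1/2}$. In the remaining region, the phases (up to the constant $2\pi$) and the principal amplitudes differ by $O(\delta^{(K-1)/2})$. We fix $K$ so that this is $O(h^{n+3})$. Then
\[ \mathcal U_\phi\psi=e^{2\pi i(\tau-\mathfrak m)}e^{-iH_\delta^w/h}\psi+O_{L^2}(h\log\lambda). \]
By (\ref{m2}), $h^{-1}H_\delta^w\psi=\delta^{D-1}\mu\psi+O(h\delta^{D-3}\log\lambda)$. With (\ref{m1}), we obtain
\begin{equation}\label{mono}
\mathcal U_\phi\psi=\psi+O_{L^2}(h\log\lambda).
\end{equation}

Propagate $\psi$ in $z$, multiply by a cutoff $\chi(z)$ equal to $1$ near $0$ with $\sum_j\chi(z+2\pi j)=1$, and periodize. This gives a function $\psi_\flat$ on the normal bundle of $\gamma$, microlocalized near $\{x=0,\zeta=1\}$. By (\ref{mono}), the terms containing $\chi'$ almost cancel, so
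\[ (hD_z-\Lambda_\phi^w)\psi_\flat=O_{L^2}(h^2\log\lambda). \]
Near that set, $|(\zeta,\eta)|_{G_b}^2-1=e^2(\zeta-\Lambda_\phi)$ with a symbol $e>0$. On half densities, $h^2P$ has Weyl symbol $|(\zeta,\eta)|_{G_b}^2+O(h^2)$. Hence, microlocally,
\[ h^2P-1=e^w(hD_z-\Lambda_\phi^w)e^w+O(h^2),\qquad e^w(1/e)^w=1+O(h^2). \]
Cut off $1/e$ and let $u_\tau$ be $(1/e)^w\psi_\flat$, cut off near $\gamma$ and pushed forward to $\M$. It satisfies the first estimate.

Let $e_1$ be the restriction of $1/e$ to $\zeta=\Lambda_\phi$. Then $(1/e)^w\psi_\flat=e_1^w\psi_\flat+O_{L^2}(h\log\lambda)$. By frequency localization, and up to a density factor comparable to $1$,
\[ u_\tau(o)=(2\pi h)^{-d/2}\int e_1(0,0,\eta)\hat\psi(\eta)\,d\eta+O(h^{1-n/2}\log\lambda). \]
By (\ref{m3}), the main term has modulus at least $c\,h^{-d/2}\delta^{d/2}\hbar^{1/(2m+1)}$. This gives the second estimate for large $b$.
\end{proof}

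\subsection{Proof of Theorem \ref{thB}}\label{pfB}

Fix a real $f_0\in C_0^\infty(\Ra)$ equal to $1$ on $[0,2]$. For $o\in\M$, set
\[ \mathcal K_\lambda(t)=\big(e^{-itP}f_0^2(\lambda^{-2}P)\big)(o,o)=\int e^{-itE}d\nu(E). \]
By Sobolev embedding, the positive measure $\nu$ has mass $O(\lambda^n)$. Let $\mathscr U_\epsilon$ be the set of metrics for which there are $o$ and $\lambda>1/\epsilon$ with
\begin{equation}\label{rev}
\big|\{t\in(0,1):|\mathcal K_\lambda(t)|>\lambda^{n-\epsilon}\}\big|>\lambda^{-1-\epsilon}.
\end{equation}
It is open, since $\mathcal K_\lambda$ depends continuously on the metric.

We claim that $\mathscr U_\epsilon$ is dense in $\mathscr E$. By Proposition \ref{flat}, it suffices to prove (\ref{rev}) for the metrics $G_b$ of Proposition \ref{quasi}, with $m$ and then $b$ large. Normalizing the length of $\gamma$ only rescales $t$ and $\lambda$, so we do this with $(0,1)$ replaced by an arbitrary fixed interval $(0,2t_0)$. Below, $C_n$ denotes constants depending only on $n$.

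The first estimate of Proposition \ref{quasi} gives $(1-f_0)(\lambda^{-2}P)u_\tau=O_{L^\infty}(\lambda^{n/2-2}\log\lambda)$, which is negligible. The Cauchy--Schwarz inequality then yields
\[ \lambda^{n-1-2n/m}\le2\|(P-\tau^2+i)u_\tau\|^2\int\frac{d\nu(E)}{1+(E-\tau^2)^2}. \]
Choose a function $\kappa$ comparable to $(1+E^2)^{-1}$ whose Fourier transform is supported in $(-t_0,t_0)$, for instance its convolution with a Fej\'er kernel. The numbers $\tau^2$ lie in a progression $E_0+b^m\Za$. Summing over $\tau$ and using Poisson's formula, we get
\[ \lambda^{n-C_n/m}\le\int\sum_{j\in\Za}\kappa(E-E_0-jb^m)\,d\nu(E)\le Cb^{-m}\sum_{|t_l|<t_0}|\mathcal K_\lambda(t_l)|,\qquad t_l=2\pi lb^{-m}. \]
The function $|\mathcal K_\lambda|$ is even and $O(\lambda^n)$. Hence $|\mathcal K_\lambda(t_l)|\ge\lambda^{n-C_n/m}$ for at least $\lambda^{1-C_n/m}$ times $t_l\in[0,t_0)$. Since $\mathcal K_\lambda'=O(\lambda^{n+2})$, half of this lower bound persists during a time $\lambda^{-2-C_n/m}$ after each of them. This proves the claim.

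Now let $G$ belong to the residual set $\mathscr E\cap\bigcap_j\mathscr U_{1/j}$. Take $o,\lambda$ as in (\ref{rev}) and $u_0=f_0^2(\lambda^{-2}P)\delta_o$. Then $\|u_0\|_{H^s}\le C\lambda^{s+n/2}$ and $|\nabla e^{-itP}u_0|\le C\lambda^{n+1}$. At the times in (\ref{rev}), we thus have $|e^{-itP}u_0|\ge\lambda^{n-\epsilon}/2$ on a ball of radius $c\lambda^{-1-\epsilon}$. Therefore
\[ \|e^{-itP}u_0\|_{L^p([0,1],L^q)}\ge c\,\lambda^{n-\frac nq-\frac1p-C_n\epsilon}. \]
Letting $\epsilon=1/j\to0$ concludes the proof. \qed

\section{Nonlinear equations}\label{secNL}

In this section we work under the assumptions of Theorem \ref{thC}. We set
\[ r=\alpha+2,\qquad\beta=\alpha s_*=\frac{\alpha n}2-1\in[1,r-1],\qquad\sigma=\frac{\beta+1/2}r<1,\qquad N(u)=|u|^\alpha u. \]
We fix $g\in(1,2)$ and $\vartheta\in(\frac12,1)$ such that $g\sigma<\vartheta$. For $\lambda\ge1$, we write
\[ L=\lambda^{-2}P,\qquad A=1+L,\qquad\partial=\lambda^{-2}\partial_t . \]
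We abbreviate $L^r(I\times\M)$ to $L^r(I)$.

\subsection{Choice of scales}

For $0<T\le1$, let
\[ S(\lambda,T)=\sup\Big\{\frac1T\|e^{-itP}f\|_{L^r([0,T])}^r\ :\ \|A^{1/2}f\|=1\Big\}. \]
By (\ref{BGT}) and a dyadic decomposition, $S(\lambda,T)\le C_\epsilon\lambda^{\beta+\epsilon}$ when $\lambda T\ge1$. Our assumption is that (\ref{Str}) fails below the exponent $\beta/r$. So there is a sequence $\lambda_0\to\infty$ with $S(\lambda_0,1)\ge\lambda_0^{\beta-o(1)}$. Note also that $S(\lambda_0,T)\ge S(\lambda_0,1)/2$.

\begin{lemm}\label{scales}
Let $\mathfrak t\in(0,1)$. There is a sequence of pairs $(\lambda,T)$, with $\lambda\to\infty$, along which $S=S(\lambda,T)$ satisfies
\begin{equation}\label{s1}
T=\lambda^{-\mathfrak t+o(1)},\qquad S=\lambda^{\beta+o(1)},\qquad\varrho:=\Big(\frac{\lambda^{\beta-1}}{TS}\Big)^{1/r}=\lambda^{-\frac{1-\mathfrak t}r+o(1)},
\end{equation}
and, for each fixed $\ell\in(0,1]$,
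\begin{equation}\label{s2}
S(\lambda,\ell T)\le(1+o(1))S,\qquad S(\ell\lambda,T)\le2\ell^{3/4}S .
\end{equation}
Moreover, if $|I|=\ell T$ with $\varrho\le\ell\le1$, then
\begin{equation}\label{s3}
\|e^{-itP}f\|_{L^r(I)}\le C\,m(I)\,\|A^{\sigma/2}f\|,\qquad m(I):=(\ell^\vartheta TS)^{1/r}.
\end{equation}
\end{lemm}

\begin{proof}
Let $0<\nu<1-\vartheta$. Over the region $\lambda T\ge1$, $T\le1$, maximize within a factor $1+\nu$ the quantity
\[ S(\lambda,T)\,\lambda^{-\beta}\exp\Big(-\tfrac14|\log(\lambda/\lambda_0)|-\nu|\log(T\lambda_0^{\mathfrak t})|\Big). \]
The upper and lower bounds above force (\ref{s1}) as $\lambda_0\to\infty$. This remains true if $\nu\to0$ slowly enough. For $\mu\ell T\ge1$, maximality gives
\[ S(\mu,\ell T)\le(1+\nu)\,\ell^{-\nu}(\mu/\lambda)^\beta e^{|\log(\mu/\lambda)|/4}S . \]
This implies (\ref{s2}). Summing over dyadic $\mu\ge\lambda$, it also implies (\ref{s3}).
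\end{proof}

From now on, all limits are taken along this sequence. We fix $\chi(t)=\chi_0(t/T)$, where $\chi_0\in C_0^\infty((0,1),[0,1])$ is Gevrey of order $g$ and equals $1$ on $[\frac14,\frac34]$. We let $X(t)=T^{-1}\int_0^t\chi$. The main result of the section is the following. The coupling is switched on by $\chi$ so that no compatibility condition is needed for Gevrey regularity in time.

\begin{prop}[Nonlinear pulses]\label{pulse}
There are $f\in H^\infty$, depending on $(\lambda,T)$, and constants $C_j$, $K_0\ge5$, $c>0$, such that
\begin{equation}\label{prof}
\|A^jf\|\le C_j\quad(j\ge0),\qquad\|{\bf 1}_{[1/K_0,K_0]}(L)f\|\ge c,
\end{equation}
and the following holds. For each fixed $\Theta\in\Ra$, the solution of
\begin{equation}\label{sw}
i\partial_tw-Pw=\frac{\Theta\chi}{TS}N(w),\qquad w(0)=f,
\end{equation}
exists on $[0,T]$ for large $\lambda$. Moreover, for every $s<2$,
\[ \sup_{[0,T]}\|A^{s/2}(w-v)\|\to0,\qquad v(t):=e^{-i\Theta X(t)A}e^{-itP}f. \]
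\end{prop}

\subsection{Linear estimates}

Below, $I$ ranges over the subintervals of $[0,T]$ of length at least $\varrho T$, and $t_I=T^{-1}\sup I$. For $\Gamma\ge0$, define
\[ [u]_\Gamma=\sup_Ie^{-\Gamma t_I}\frac{\|u\|_{L^r(I)}}{m(I)},\qquad[F]_\Gamma'=\sup_Ie^{-\Gamma t_I}\frac{\|F\|_{L^{r'}(I)}}{m(I)^{r-1}}. \]
Given a radius $\rho\in(0,1]$, define also
\[ |u|_{J,\Gamma}=\sum_{j\le J}\frac{\rho^j}{j!^g}[\partial^ju]_{\Gamma+j},\qquad|F|_{J,\Gamma}'=\sum_{j\le J}\frac{\rho^j}{j!^g}[\partial^jF]_{\Gamma+j}'. \]
The H\"older inequality and the Leibniz rule give, uniformly in $J$,
\begin{equation}\label{alg}
|\chi u_1\cdots u_{r-1}|_{J,\Gamma_1+\dots+\Gamma_{r-1}}'\le C\prod_k|u_k|_{J,\Gamma_k}.
\end{equation}
For $F$ vanishing near $t=0$, let
\[ \Du F(t)=\frac{-i}{TS}\int_0^te^{-i(t-t')P}F(t')\,dt' . \]
This operator commutes with $\partial$. The point of the next lemma is that it loses less than one time derivative, and no factor $\lambda^\epsilon$.

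\begin{lemm}\label{lin}
Let $\Gamma\ge1$ be fixed and $J\le\varrho^{-1/2}+1$. For large $\lambda$, with constants independent of $\Gamma$ and $J$,
\begin{gather}
|\Du F|_{J-1,\Gamma}\le C\rho^{-1}\Gamma^{g\sigma-\vartheta}|F|_{J,\Gamma}',\label{l1}\\
\sup_{[0,T]}\|A^{1/2}\Du F\|\le C\big([F]_0'+[\partial F]_0'\big).\label{l2}
\end{gather}
\end{lemm}

\begin{proof}
Let $1\le\Gamma',K\le1/(2\varrho)$, and let $B$ be a function of $P$. We first claim that
\begin{equation}\label{l3}
[B\Du F]_{\Gamma'}\le C\|A^\sigma B\|\,\Gamma'^{-\vartheta}[F]_{\Gamma'}'.
\end{equation}
If $|I|\le T/\Gamma'$, cover $[0,\sup I]$ by intervals $I_0\supset I,I_1,\dots$ of length $T/\Gamma'$, from right to left. Use (\ref{s3}) and its dual, together with the Christ--Kiselev lemma \cite{CK} for $I_0$. The contribution of $I_k$ to the $L^r(I)$ norm is then at most $C\|A^\sigma B\|$ times
\[ \frac{m(I)m(I_k)}{TS}\|F\|_{L^{r'}(I_k)}\le C\,m(I)\,\Gamma'^{-\vartheta}e^{\Gamma't_I-k}[F]_{\Gamma'}' . \]
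Sum over $k$. A longer $I$ is split into pieces of length comparable to $T/\Gamma'$, whose bounds decay geometrically. This proves (\ref{l3}).

Next, the equation satisfied by $\Du F$ can be written
\begin{equation}\label{l4}
\Du F=(K+L)^{-1}\Du(KF+i\partial F)-E_KF,\qquad E_K:=\frac{(K+L)^{-1}}{\lambda^2TS}.
\end{equation}
Since $H^1\subset L^r$, the operator $A^{-1/2}:L^2\to L^r$ has norm $O(\lambda^{n/2-n/r})$. For $p\ge r'$, the Sobolev inequality in time bounds $\|F\|_{L^p(I,L^{r'})}$ by $C\lambda^{2/r'-2/p}(\|F\|_{L^{r'}(I)}+\|\partial F\|_{L^{r'}(I)})$. Taking $p=r$ and $p=\infty$, we obtain
\begin{equation}\label{l5}
[E_KF]_{\Gamma'}\le C\varrho^2\big([F]_{\Gamma'}'+[\partial F]_{\Gamma'}'\big),\qquad\sup_{[0,T]}\|A^{1/2}E_1F\|\le C\varrho\big([F]_0'+[\partial F]_0'\big).
\end{equation}
Now (\ref{l2}) follows from (\ref{l4}) with $K=1$ and the dual of (\ref{s3}). Since $\|A^\sigma(K+L)^{-1}\|\le K^{\sigma-1}$, we also get
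\[ [\Du F]_{\Gamma'}\le C\,\Gamma'^{-\vartheta}K^\sigma\big([F]_{\Gamma'}'+K^{-1}[\partial F]_{\Gamma'+1}'\big). \]
Apply this to $\partial^jF$ with $\Gamma'=\Gamma+j$ and $K=(j+1)^g$. Summing over $j<J$ gives (\ref{l1}).
\end{proof}

\subsection{The profile}

\begin{lemm}\label{profile}
There are $f\in H^\infty$ satisfying {\rm(\ref{prof})} and a constant $\rho_0>0$ such that
\begin{gather}
\sum_{j\ge0}\frac{\rho_0^j}{j!^g}\|A^{\sigma/2}L^jf\|\le4,\label{p1}\\
\sup_{[0,T]}\big\|A^{-1/2}\big(Q(t)-X(t)Af\big)\big\|\to0,\qquad Q(t):=\frac1{TS}\int_0^t\chi\,e^{it'P}N(e^{-it'P}f)\,dt'.\label{p2}
\end{gather}
\end{lemm}

\begin{proof}
Let $0\le\omega\le1$ be a weight on $[0,T]$ with bounded total variation. By (\ref{s2}) and approximation by step functions,
\begin{equation}\label{wt}
\frac1{TS}\int_0^T\omega\,\|e^{-itP}f\|_{L^r}^r\,dt\le\Big(\frac1T\int_0^T\omega+o(1)\Big)\|A^{1/2}f\|^r,
\end{equation}
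uniformly in $f$ and $\omega$. Use this for $\omega=\chi$ and $\omega=1-\chi$, and recall the definition of $S$. We find that for $\omega=\chi$, the supremum of the left hand side over $\|A^{1/2}f\|=1$ is $X(T)+o(1)$.

This remains true if we require $f={\bf 1}_{[0,E]}(P)f$ and integrate only over a compact set $\Omega\subset\M$, with $E$ and $\Omega$ large depending on $\lambda$. The restricted functional is weakly continuous, so it has a maximizer $f$. With $u=e^{-itP}f$, the Euler--Lagrange equation reads
\[ (X(T)+o(1))Af={\bf 1}_{[0,E]}(P)\frac1{TS}\int\chi\,e^{itP}{\bf 1}_\Omega N(u)\,dt. \]
Apply $L^j$, integrate by parts in time, and use the dual of (\ref{s3}). This gives $\|A^{1-\sigma/2}L^jf\|\le C[\partial^j(\chi N(u))]_0'$. On the other hand, for $K\ge1$,
\[ [\partial^ju]_0\le C\|A^{\sigma/2}L^jf\|,\qquad\|A^{\sigma/2}L^jf\|\le K^j+K^{\sigma-1}\|A^{1-\sigma/2}L^jf\|. \]
So the sum $Y(\rho_0)$ in (\ref{p1}) satisfies $Y\le e^{\rho_0K}+CK^{\sigma-1}Y^{r-1}$ for $\rho_0\le1$. It is continuous in $\rho_0$, and $Y(0)\le1$. For a large fixed $K$, it therefore stays below $4$ on $[0,1/K]$.

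This proves (\ref{p1}) and the first part of (\ref{prof}). By (\ref{s2}), the part of $f$ where $L<1/K_0$ contributes $O(K_0^{-3/(8r)})(TS)^{1/r}$ to $\|u\|_{L^r([0,T])}$. The part where $L>K_0$ is also negligible, by (\ref{p1}). Since $X(T)\ge1/2$, the second part of (\ref{prof}) follows.

Finally, H\"older's inequality and (\ref{wt}) give, uniformly in $t$,
\[ \|A^{-1/2}Q(t)\|\le X(t)+o(1),\qquad\|A^{-1/2}(Q(T)-Q(t))\|\le X(T)-X(t)+o(1). \]
As $\langle Q(T),f\rangle\ge X(T)-o(1)$, we deduce ${\rm Re}\langle Q(t),f\rangle\ge X(t)-o(1)$. Expanding the square of the norm in (\ref{p2}) shows that it tends to zero.
\end{proof}

\subsection{Proof of Proposition \ref{pulse}}

We take $f$ as in Lemma \ref{profile}, $u=e^{-itP}f$, $\rho=\rho_0/4$ and $J=\lfloor\varrho^{-1/2}\rfloor$. Thus $J$ is at least a positive power of $\lambda$. Constants may now depend on $\Theta$. We run the Picard iteration
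\[ w_0=v,\qquad w_{k+1}=u+\Theta\,\Du(\chi N(w_k)). \]

\smallskip\noindent{\it Step 1: bounds on $v$.} We have
\begin{equation}\label{rep}
v(t)=e^{-i\Theta X(t)}u(\tilde t),\qquad\tilde t=t+\Theta\lambda^{-2}X(t).
\end{equation}
In the variable $\lambda^2t$, this change of time is the identity plus a bounded function whose derivative tends to zero in each Gevrey norm of order $g$ and fixed radius. By (\ref{s3}), (\ref{p1}) and the Fa\`a di Bruno formula, $\sum_j(2\rho)^jj!^{-g}[\partial^jv]_0$ is bounded. By (\ref{alg}) and Lemma \ref{lin}, the error $z=w_1-v$ is therefore bounded in $|\cdot|_{J,1}$, even with radius $2\rho$. Also, $A^{1/2}z$ and $A^{1/2}\partial z$ are bounded in $L^\infty L^2$.

\smallskip\noindent{\it Step 2: the error is small.} By (\ref{rep}), $e^{itP}N(v(t))=e^{-i\Theta X(t)A}e^{i\tilde tP}N(u(\tilde t))$. In the integral defining $w_1$, take $\tilde t$ as the new variable. Since $\|AN(u)\|\le C\lambda^{\beta+1}$, the resulting changes in the Jacobian, in the endpoint, in $\chi$ and in $X$ cost $O(\varrho^r)$ in $L^2$. Hence
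\[ e^{itP}z(t)=-i\Theta\int_0^te^{-i\Theta XA}\,d(Q-XAf)+O_{L^2}(\varrho^r). \]
An integration by parts and (\ref{p2}) give $A^{-3/2}z\to0$ in $L^\infty L^2$. By interpolation, $A^{\sigma/2}z\to0$ in $L^\infty L^2$.

We next show that $[z]_0\to0$. Let
\[ \mathcal R=(i\partial_t-P)z=\frac{\Theta\chi}{TS}N(v)-\frac{\Theta\chi}TAv,\qquad z_1=A^{-1}(z+i\partial z)=z+\lambda^{-2}A^{-1}\mathcal R . \]
By (\ref{l5}), $[z_1-z]_0\to0$ and $A^{\sigma/2}z_1\to0$ in $L^\infty L^2$. Moreover, $(i\partial_t-P)z_1=A^{-1}(\mathcal R+i\partial\mathcal R)$. If $|I|=\ell T$, Duhamel's formula on $I$, (\ref{s3}) and the Christ--Kiselev lemma give
\[ \|z_1\|_{L^r(I)}\le m(I)\big(o(1)+C\ell^\vartheta\big). \]
Fix a small $\ell_1$, and split longer intervals into pieces of length comparable to $\ell_1T$. We get
\[ [z_1]_0\le C\ell_1^{-(1-\vartheta)/r}\big(o(1)+\ell_1^\vartheta\big). \]
As $\vartheta>1/2$ and $\ell_1$ is arbitrary, $[z]_0\to0$. Interpolation in time with the bounds of Step 1 gives $[\partial^jz]_0\to0$ for each $j$. The bound with radius $2\rho$ controls the tail of the series, so $|z|_{J,1}\to0$.

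\smallskip\noindent{\it Step 3: iteration.} Let $\epsilon_k=|w_{k+1}-w_k|_{J-k,\Gamma}$. By (\ref{alg}) and (\ref{l1}), for $1\le k\le J$,
\[ \epsilon_k\le C\,\Gamma^{g\sigma-\vartheta}\Big(|v|_{J,0}+e^\Gamma\sum_{l<k}\epsilon_l\Big)^\alpha\epsilon_{k-1}. \]
Fix $\Gamma$ large. Since $\epsilon_0\to0$, we get $\epsilon_k\le2^{-k}\epsilon_0$ for large $\lambda$. By (\ref{l2}),
\begin{equation}\label{it}
\sup_{[0,T]}\|A^{1/2}\partial^j(w_{k+1}-w_k)\|\le C2^{-k}\epsilon_0,\qquad j\le1,\quad1\le k<J.
\end{equation}
In particular, $w_k$ and $\partial w_k$ are bounded in $L^\infty L^2$, uniformly in $k\le J$. The equation for $w_{k+1}$ and the embedding $H^2\subset L^\infty$ give
\[ \|Aw_{k+1}\|\le C+C\varrho^r\|Aw_k\|^{\alpha+1}. \]
So $\|Aw_k\|\le C$ on $[0,T]$ for all $k\le J$.

Let $y_k$ be the supremum of $(TS)^{-1}\int\|w_k\|_{L^\infty}^\alpha dt$ over intervals of length $1/\lambda$. Use (\ref{BGT}) with $(p,q)=(\alpha,\infty)$, and the Moser inequality $\|AN(w)\|\le C\|w\|_{L^\infty}^\alpha\|Aw\|$. We find
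\[ y_0\le\varrho^r\lambda^{o(1)},\qquad y_{k+1}\le\varrho^r\lambda^{o(1)}(1+y_k)^\alpha . \]
Hence $y_J\le\varrho^r\lambda^{o(1)}$. Summing over $\lambda T$ intervals and using (\ref{s1}), we obtain
\begin{equation}\label{inf}
\frac1{TS}\int_0^T\|w_J\|_{L^\infty}^\alpha\,dt\le\lambda^{o(1)}.
\end{equation}

\smallskip\noindent{\it Step 4: the exact solution.} By (\ref{it}), $w_J$ solves (\ref{sw}) up to an error $O(\lambda^C2^{-J})$ in $L^\infty L^2$. Let $w$ be the maximal $H^2$ solution of (\ref{sw}); it takes values in $H^\infty$. As long as $\|w-w_J\|_{L^\infty}\le1$, (\ref{inf}) and Gronwall's lemma give
\[ \|Aw\|\le e^{\lambda^{o(1)}},\qquad\|w-w_J\|\le e^{\lambda^{o(1)}}\lambda^C2^{-J}. \]
The factor $2^{-J}$ beats $e^{\lambda^{o(1)}}$. By interpolation, $w-w_J=O(\lambda^{-\infty})$ in $H^s$ for each $s<2$, hence in $L^\infty$. So $w$ exists on $[0,T]$ and obeys these bounds there. Finally, $A(w_J-v)$ is bounded in $L^\infty L^2$, and $w_J-v\to0$ in that space by Step 2 and (\ref{it}). Interpolating once more completes the proof. \qed

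\subsection{Proof of Theorem \ref{thC}}\label{pfC}

Let $\Theta$ have the sign chosen in (NLS), and set $a_\Theta=(|\Theta|/TS)^{1/\alpha}$. Then $a_\Theta w$ solves (NLS) on $[T/4,3T/4]$. Move the origin of time to $T/2-\Theta\lambda^{-2}X(T/2)$ and multiply by $e^{i\Theta X(T/2)}$. We obtain a solution of (NLS) of the form
\[ u_\Theta(t)=a_\Theta\Big(e^{-it\Theta A/T}e^{-i(t+T/2)P}f+o(1)\Big),\qquad0\le t\le T/5, \]
where $o(1)$ refers to the norm $\|A^{s_*/2}\cdot\|$.

Let $\Theta'=\Theta+\Theta/|\Theta|$ with $|\Theta|$ large, and let $t_1=T/K_0$. On the spectral window of (\ref{prof}), $|e^{it_1A/T}-1|$ is bounded below. Also, $a_{\Theta'}/a_\Theta=1+O(1/|\Theta|)$. Hence, for $0\le s\le s_*$ and $\lambda$ large, with $\varepsilon=a_\Theta\lambda^s$,
\begin{equation}\label{end}
\begin{gathered}
\|u_\Theta(0)\|_{H^s}+\|u_{\Theta'}(0)\|_{H^s}\le C\varepsilon,\\
\|u_\Theta(0)-u_{\Theta'}(0)\|_{H^s}\le C\varepsilon/|\Theta|,\qquad\|u_\Theta(t_1)-u_{\Theta'}(t_1)\|_{H^s}\ge c\,\varepsilon .
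\end{gathered}
\end{equation}
The constants come from (\ref{prof}), and do not depend on $\Theta$, $s$ or $\mathfrak t$. Moreover $t_1\to0$, and by (\ref{s1}),
\[ \varepsilon=\lambda^{s-s_*+\mathfrak t/\alpha+o(1)}. \]

Given $s<s_*$, choose $\mathfrak t<\alpha(s_*-s)$. Then $\varepsilon\to0$ for each $\Theta$. As $|\Theta|$ is arbitrarily large, (\ref{end}) proves the first item of Theorem \ref{thA}.

For the second item, let $j,k$ be large integers. Let $\mathcal S_{j,k}$ be the set of $s\in(s_c,s_*)$ such that $1/(2j)<\varepsilon<1/j$ for one of the above pairs of solutions with $|\Theta|=k$ and $t_1<1/k$. This set is open. It is dense, because $s_*-\mathfrak t/\alpha$ describes $(s_c,s_*)$ as $\mathfrak t$ describes $(0,1)$. Let $s$ belong to all the sets $\mathcal S_{j,k}$. By (\ref{end}), the ball of radius $C/j$ in $H^s$ contains two data at distance at most $C/(jk)$ whose solutions are $c/(2j)$ apart before time $1/k$. Letting $k\to\infty$ for each $j$ excludes uniform stability. \qed

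\begin{thebibliography}{99}\small
\bibitem{BSS} M. Blair, H. Smith, C. Sogge, {\it On Strichartz estimates for Schr\"odinger operators in compact manifolds with boundary}, Proc. Amer. Math. Soc. 136 (2008).
\bibitem{BM} J.-M. Bouclet, H. Mizutani, {\it Global in time Strichartz inequalities on asymptotically flat manifolds with temperate trapping}, arXiv (2016).
\bibitem{Bo} J. Bourgain, {\it Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}, Geom. Funct. Anal. 3 (1993).
\bibitem{BGT1} N. Burq, P. G\'erard, N. Tzvetkov, {\it An instability property of the nonlinear Schr\"odinger equation on $S^d$}, Math. Res. Lett. 9 (2002).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, {\it Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{BGT2} N. Burq, P. G\'erard, N. Tzvetkov, {\it Bilinear eigenfunction estimates and the nonlinear Schr\"odinger equation on surfaces}, Invent. Math. 159 (2005).
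\bibitem{BGH} N. Burq, C. Guillarmou, A. Hassell, {\it Strichartz estimates without loss on manifolds with hyperbolic trapped geodesics}, Geom. Funct. Anal. 20 (2010).
\bibitem{CK} M. Christ, A. Kiselev, {\it Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
\bibitem{CP} Y. Colin de Verdi\`ere, B. Parisse, {\it Singular Bohr--Sommerfeld rules}, Comm. Math. Phys. 205 (1999).
\bibitem{GT} V. Gelfreich, D. Turaev, {\it Universal dynamics in a neighborhood of a generic elliptic periodic point}, Regul. Chaotic Dyn. 15 (2010).
\bibitem{He} S. Herr, {\it The quintic nonlinear Schr\"odinger equation on three-dimensional Zoll manifolds}, Amer. J. Math. 135 (2013).
\bibitem{HTT} S. Herr, D. Tataru, N. Tzvetkov, {\it Global well-posedness of the energy-critical nonlinear Schr\"odinger equation with small initial data in $H^1(\mathbb T^3)$}, Duke Math. J. 159 (2011).
\bibitem{HS} X. Huang, C. Sogge, {\it Strichartz estimates for the Schr\"odinger equation on Zoll manifolds}, arXiv:2505.00884.
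\bibitem{HSTZ} X. Huang, C. Sogge, Z. Tao, Z. Zhang, {\it Lossless Strichartz and spectral projection estimates on unbounded manifolds}, arXiv:2504.07238.
\bibitem{KT} W. Klingenberg, F. Takens, {\it Generic properties of geodesic flows}, Math. Ann. 197 (1972).
\bibitem{MF} V. Maslov, M. Fedoriuk, {\it Semi-classical approximation in quantum mechanics}, Reidel (1981).
\bibitem{Ol} F. Olver, {\it Second-order linear differential equations with two turning points}, Philos. Trans. Roy. Soc. London A 278 (1975).
\bibitem{SZ} J. Sj\"ostrand, M. Zworski, {\it Quantum monodromy and semi-classical trace formulae}, J. Math. Pures Appl. 81 (2002).
\bibitem{Th} L. Thomann, {\it The WKB method and geometric instability for nonlinear Schr\"odinger equations on surfaces}, Bull. Soc. Math. France 136 (2008).
\bibitem{Wa} W.-M. Wang, {\it Spectral methods in PDE}, arXiv:1009.0993.
\bibitem{Zh} Z. Zhang, {\it Strichartz and spectral projection estimates on asymptotically conic manifolds}, arXiv:2605.07629.
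\bibitem{ZGJT} V. Zharnitsky, E. Grenier, C. Jones, S. Turitsyn, {\it Stabilizing effects of dispersion management}, Physica D 152--153 (2001).
\bibitem{Zw} M. Zworski, {\it Semiclassical analysis}, Amer. Math. Soc. (2012).
\end{thebibliography}

\end{document}
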